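\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\dist}{dist}

\title{Borel Summation of Selberg Integrals\\ and the Law of Gaussian Multiplicative Chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The law of Gaussian multiplicative chaos in dimensions one and two is recovered from its integer moments. For a general logarithmically correlated field, the Laplace functional is expressed in the whole subcritical phase by an explicit series of Selberg-type integrals with a Bessel kernel. The intermittency expansions of the Laplace and Mellin transforms of the total mass are proved to be Borel summable. It follows that they determine the law, as conjectured by Ostrovsky, and that the replica method is valid at high temperature. The proof rests on a dimension-free bound for Gaussian integrals with complex variance. As an application, a distribution whose moments are the Selberg integrals of the Barnes beta density $\beta_{M,M}$ is computed for every $M$.
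\end{abstract}

A Gaussian multiplicative chaos has only finitely many positive integer moments. We ask whether they nevertheless determine its law. The basic example is the limit lognormal measure $M_\mu$ on the unit interval, with intermittency $0<\mu<2$, for which
\[
\E\Bigl[\Bigl(\int_0^1\varphi\,dM_\mu\Bigr)^l\Bigr]
=S_{\mu,l}[\varphi]\triangleq\int_{[0,1]^l}e^{\mu H_l(x)}\prod_{i=1}^l\varphi(x_i)\,dx_i,
\qquad H_l(x)=\sum_{i<j}\log\frac1{|x_i-x_j|}.
\]
These Selberg integrals are infinite for $l\ge 2/\mu$. At every $\mu>0$, therefore, all but finitely many terms of the moment series of the Laplace transform are infinite.

We prove that this series can be summed. Let $I_0$ be the modified Bessel function, and replace $e^{\mu H_l}$ by its Borel transform $I_0(2\sqrt{tH_l})$. Then all terms are finite, the series converges, and
\[
\E\Bigl[e^{-\int\varphi\,dM_\mu}\Bigr]
=\lim_{\epsilon\downarrow0}\frac1\mu\int_0^\infty e^{-t/\mu}\,t^{-\epsilon t}
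\Bigl\{\sum_{l=0}^\infty\frac{(-1)^l}{l!}\int_{[0,1]^l} I_0\bigl(2\sqrt{tH_l(x)}\bigr)\prod_{i=1}^l\varphi(x_i)\,dx_i\Bigr\}dt
\]
for every subcritical $\mu$. For small $\mu$ one can set $\epsilon=0$. The same formula holds for general logarithmically correlated fields and reference measures in the plane. This bears on three lines of work.

The first is the computation of the law of the total mass. Closed formulas were predicted for the circle in \cite{FB} and for the interval in \cite{FLDR}, \cite{O09}, \cite{O13a}. They were proved by Remy \cite{Remy} and by Remy and Zhu \cite{RZ}, \cite{RZ2} with methods of conformal field theory that go back to \cite{KRV}. Chhaibi and Najnudel \cite{CN} treated the circle by orthogonal polynomials. These results need an exactly integrable covariance and special test functions. Our formula is a series rather than a finite product, but it needs no integrability, and it gives the joint law of the masses of any finite family of sets.

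The second is the replica method. The Taylor coefficients of $S_{\mu,l}$ in $\mu$ are polynomials in $l$. Substituting a complex number for $l$ gives the intermittency expansion of the Mellin transform, which Ostrovsky derived as a formal series in \cite{O09} and \cite{O16}. He conjectured in \cite{O16} that it determines the law of the total mass; see also \cite[Section 1.2]{O18}. We prove that the Mellin transform is its Borel sum. Borel summability is classical for polynomial interactions in two dimensions \cite{EMS}. For the exponential interaction, resummation in the cosmological constant was studied in quantum mechanics in \cite{GM}, and the Borel plane of the explicit Liouville three-point function was analyzed in \cite{BCMM}. We know of no earlier summability theorem for a chaos whose law was not already known. The chaos itself is analytic in $\sqrt\mu$ (see \cite{Jego} and its references). That does not give analyticity of its Laplace or Mellin transform, since the complex mass is not confined to a half-plane.

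The third is the theory of Barnes beta distributions. Ostrovsky \cite{O13} viewed the Selberg integral as a map that sends $\beta_{1,1}$ to a product involving $\beta_{2,2}^{-1}$. He asked how to compute a distribution with moments $S_{\mu,l}[\text{pdf of }\beta_{M,M}]$. Our formula does this for all $M$.

The proof has two ingredients. One is a multiscale expansion indexed by trees, in the spirit of the phase cell expansions of constructive field theory \cite{BF}. The other is a bound for Gaussian integrals with complex variance, obtained by bending the contour of integration with the metric projection onto a convex set. It reduces the cost of keeping the chaos in a half-plane to a small ball probability.

Section 1 fixes the setting and Section 2 states the results. Section 3 contains examples, and Section 4 treats the Barnes beta densities. All results of Section 2 are proved in Section 5. Section 6 summarizes them and lists what remains open.

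\section{Review of Multiplicative Chaos}

Let $m$ be a probability measure with compact support $D\subset\R^2$. Write $B(z,r)$ for the closed disc and $m(z,r)=m(B(z,r))$. Sobolev spaces are denoted by $H^s$.

\begin{definition}\label{def:K}
A symmetric kernel $K(x,y)=-\log|x-y|+h(x,y)$ is \emph{admissible} if $h\in H^{2+\varepsilon}$ in a neighborhood of $D\times D$ for some $\varepsilon>0$, and $\langle f,Kf\rangle>0$ for every nonzero real $f\in H^{-1}(\R^2)$ supported in $D$.
\end{definition}

\begin{definition}\label{def:m}
Given $\alpha>0$, the measure $m$ is \emph{$\alpha$-regular} if there are $C$ and $p_0\in(1,2]$ such that, for $z\in D$, $0<r'\le r\le1$ and $p=p_0$,
\begin{equation}\label{reg}
m(z,2r)\le C\,m(z,r),\qquad
\int_{B(z,r)}m(y,r')^{p-1}\,m(dy)\le C\Bigl(\frac{r'}{r}\Bigr)^{\alpha(p-1)}m(z,r)^p .
\end{equation}
\end{definition}

By Jensen's inequality, \eqref{reg} then holds for all $1<p\le p_0$. Length on an interval or circle is $1$-regular, and area on a square or disc is $2$-regular. By the reverse H\"older inequality this remains true after multiplication by any Muckenhoupt $A_\infty$ weight, such as $x^{\lambda_1}(1-x)^{\lambda_2}$ on $[0,1]$ with $\lambda_1,\lambda_2>-1$.

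Throughout, $K$ is admissible and $m$ is $\alpha$-regular. After a dilation we may assume that $\operatorname{diam}D\le1$. Let $X$ be the centered Gaussian field with covariance $K$. For $0\le\mu<2\alpha$ the chaos
\[
M_\mu(dz)=e^{\sqrt\mu X(z)-\frac\mu2\E X(z)^2}\,m(dz)
\]
is the limit of a uniformly integrable martingale \cite{Kahane}, as also follows from Lemma \ref{fine} below. It does not depend on the martingale approximation used \cite{Shamov}. In the examples above, $\mu<2\alpha$ is the whole subcritical phase. Set
\[
H_l(z)=\sum_{1\le i<j\le l}K(z_i,z_j),\qquad S_l(\mu)=\int_{D^l}e^{\mu H_l}\,dm^{\otimes l}.
\]
Then $\E[M_\mu(D)^l]=S_l(\mu)$ whenever $S_l(\mu)$ is finite.

Restricting the integral in \eqref{reg} to $B(z,r')$ gives $m(z,r')\le C(r'/r)^{\alpha(1-1/p_0)}m(z,r)$. This has two consequences. First, there is $\Lambda\ge2$ such that
\begin{equation}\label{perfect}
D\cap\{y:\ r/\Lambda\le|y-z|\le r\}\ne\emptyset,\qquad z\in D,\ 0<r\le1 .
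\end{equation}
Second, $\sup_{z\in D}\int e^{c_1|K(z,y)|}m(dy)<\infty$ for some $c_1>0$. Integrating one variable at a time with H\"older's inequality, we get
\begin{equation}\label{mombound}
\int_{D^l}e^{\mu|H_l|}\,dm^{\otimes l}\le C^l\qquad\text{if }\mu l\le c_1 .
\end{equation}

Finally we recall the intermittency expansion \cite{O16}. Expand $H_l^j$ and group the terms by the set of variables that occur in them. This gives numbers $c_{j,i}$, zero for $i>2j$, such that for small $\mu$
\begin{equation}\label{Pj}
S_l(\mu)=\sum_{j\ge0}P_j(l)\,\mu^j,\qquad P_j(q)\triangleq\sum_{i=0}^{2j}\binom qi c_{j,i},\qquad
\E\bigl[(M_\mu(D)-1)^i\bigr]=\sum_{j\ge i/2}c_{j,i}\,\mu^j .
\end{equation}
The last identity follows from the first by binomial inversion. The \emph{intermittency expansion} of $\E[M_\mu(D)^q]$ is the formal series $\sum_jP_j(q)\mu^j$.

\section{The Law of the Chaos}

A function $F$ is the \emph{Borel sum} of $\sum a_j\mu^j$ if $b(t)=\sum a_jt^j/j!$ converges near $0$, continues analytically along $[0,\infty)$ with $|b(t)|\le Ce^{Rt}$ there, and $F(\mu)=\int_0^\infty e^{-t}b(\mu t)\,dt$ for $0<\mu<1/R$. Recall that $I_0(2\sqrt x)=\sum_j x^j/j!^2$.

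\begin{definition}
For a Borel function $\varphi$ on $D$ that lies between two positive constants, let
\begin{equation}\label{Bdef}
\cB[\varphi](t)\triangleq\sum_{l=0}^\infty\frac{(-1)^l}{l!}\int_{D^l}I_0\bigl(2\sqrt{tH_l(z)}\bigr)\prod_{i=1}^l\varphi(z_i)\,m(dz_i).
\end{equation}
\end{definition}

\begin{theorem}[Laplace Functional]\label{law}
The function $\cB[\varphi]$ is entire, and there are $C,R$ such that $|\cB[\varphi](t)|\le Ce^{Rt}$ for $t\ge0$ and
\begin{equation}\label{small}
\E\Bigl[e^{-\int\varphi\,dM_\mu}\Bigr]=\int_0^\infty e^{-t}\,\cB[\varphi](\mu t)\,dt,\qquad 0<\mu<1/R .
\end{equation}
For every $0<\mu<2\alpha$,
\begin{equation}\label{all}
\E\Bigl[e^{-\int\varphi\,dM_\mu}\Bigr]=\lim_{\epsilon\downarrow0}\frac1\mu\int_0^\infty e^{-t/\mu}\,t^{-\epsilon t}\,\cB[\varphi](t)\,dt .
\end{equation}
\end{theorem}

\begin{corollary}[Dependence Structure]
Let $D_1,\dots,D_k$ be a Borel partition of $D$. The joint Laplace transform of $(M_\mu(D_1),\dots,M_\mu(D_k))$ at $\lambda_1,\dots,\lambda_k>0$ is given by \eqref{all} with $\varphi=\sum_j\lambda_j1_{D_j}$.
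\end{corollary}

\begin{theorem}[Replica Expansion]\label{replica}
For $\Re(q)<1$, the Mellin transform $\E[M_\mu(D)^q]$ is the Borel sum of $\sum_jP_j(q)\mu^j$, with constants locally uniform in $q$. For $0<\Re(q)<1$ it is real-analytic in $\mu\in(0,2\alpha)$. Hence the intermittency expansion determines the law of $M_\mu(D)$ for every $\mu<2\alpha$.
\end{theorem}

Cauchy's formula in $q$ now justifies the limit of zero replicas.

\begin{corollary}[Free Energy]
$\E[\log M_\mu(D)]$ is the Borel sum of $\sum_jP_j'(0)\mu^j$.
\end{corollary}

Both theorems come from an estimate at complex intermittency. Write
\[
\cL(\lambda,\mu)=\E\bigl[e^{-\lambda M_\mu(D)}\bigr],\qquad \cD_R=\{\mu\in\mathbb C:\ \Re(1/\mu)>R\}.
\]
The disc $\cD_R$ is tangent to the imaginary axis at $0$. This matters, because in a sector of opening less than $\pi$ a bounded function can decay faster than every $e^{-c/\mu}$ without vanishing.

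\begin{theorem}[Complex Intermittency]\label{disc}
For $0<\mu_1<2\alpha$ there are $C,R$ such that, for all $0\le\mu_0\le\mu_1$ and $\lambda>0$, the function $\mu\mapsto\cL(\lambda,\mu_0+\mu)$ extends holomorphically to $\cD_R$ and satisfies there
\[
|\cL(\lambda,\mu_0+\mu)-\cL(\lambda,\mu_0)|\le C|\mu|\min(\lambda,1).
\]
In particular, $\cL(\lambda,\cdot)$ is real-analytic on $(0,2\alpha)$.
\end{theorem}

\begin{corollary}[Moment Problem]\label{unique}
Let $Z_\mu\ge0$, $0<\mu<2\alpha$, be random variables with $\E[Z_\mu^l]=S_l(\mu)$ whenever $S_l(\mu)<\infty$. Suppose that for each $\lambda>0$ the function $\mu\mapsto\E[e^{-\lambda Z_\mu}]$ is real-analytic and has a bounded holomorphic extension to some $\cD_R$. Then $Z_\mu=M_\mu(D)$ in law for all $\mu$.
\end{corollary}

Only finitely many moments are prescribed at each $\mu$, so some hypothesis that links different values of $\mu$ is unavoidable.

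\section{Examples}

\begin{example}[Interval]
If $D$ lies in the open unit disc of $\mathbb C$, then
\[
-\log|x-y|=G(x,y)+\sum_{n\ge1}\Re(x^n\bar y^n)/n,
\]
where $G$ is the Dirichlet Green function of the disc. The first term is strictly positive definite and the second is positive semidefinite. So $-\log|x-y|$ is admissible on $D$ and on its translates. Taking $D=[0,1]$ gives the formula in the introduction.
\end{example}

\begin{example}[Circle]
Let $m$ be uniform on a circle of radius $1/2$ and $K=-\log|x-y|$. By Dyson's integral, $S_l(\mu)$ is the value at $q=l$ of
\begin{equation}\label{FB}
2^{\mu q(q-1)/2}\,\frac{\Gamma(1-q\mu/2)}{\Gamma(1-\mu/2)^q}.
\end{equation}
This function is analytic at $\mu=0$. Its Taylor coefficients are polynomials in $q$, so they equal $P_j(q)$. A convergent series is its own Borel sum, so Theorem \ref{replica} shows that \eqref{FB} equals $\E[M_\mu(D)^q]$ for $0<q<1$ and all $\mu<2$. The first factor comes from the mean of the field over the circle. The second is the Fyodorov--Bouchaud formula, first proved in \cite{Remy}. Thus the original replica argument of \cite{FB} becomes a proof.
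\end{example}

\begin{example}[Free fields]
Let $m$ be normalized area on a square. The Dirichlet Green function of a larger bounded domain is admissible. So is the covariance of the massive free field, for which the worst singularity of $h$ is $|x-y|^2\log|x-y|$. In the massive case $\cL(\lambda,\mu)$ is the partition function of the exponential interaction of H\o egh-Krohn \cite{HK} with a space cutoff. For every $\lambda>0$ it is the Borel sum of its perturbation series in the squared charge $\mu$, and \eqref{all} computes it for all $\mu<4$.
\end{example}

\section{$\beta_{M,M}$ and the Selberg Integral}

Let $a_1,\dots,a_M$ and $b_0,\dots,b_M$ be positive. By the existence theorem of \cite{O13} and its corollary, $\beta_{M,M}$ is the absolutely continuous law on $(0,1)$ with
\[
\eta(q)\triangleq\E[\beta_{M,M}^q]=\exp\Bigl(\int_0^\infty(e^{-qt}-1)e^{-b_0t}k(t)\frac{dt}t\Bigr),\qquad
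k(t)=\prod_{j=1}^M\frac{1-e^{-b_jt}}{1-e^{-a_jt}},
\]
for $q>-b_0$. Denote its density by $\varphi_M$.

\begin{theorem}\label{barnes}
Let $0<\mu<2$. The distribution $\int\varphi_M\,dM_\mu$ has the moments $S_{\mu,l}[\varphi_M]$ whenever these are finite. Its Laplace transform at $\lambda>0$ is
\[
\lim_{\epsilon\downarrow0}\frac1\mu\int_0^\infty e^{-t/\mu}t^{-\epsilon t}\sum_{l=0}^\infty\frac{(-\lambda)^l}{l!}
\int_{[0,1]^l}I_0\bigl(2\sqrt{tH_l(x)}\bigr)\prod_{i=1}^l\varphi_M(x_i)\,dx_i\;dt .
\]
It is the only family with these moments in the class of Corollary \ref{unique}.
\end{theorem}

\begin{proof}
It suffices to show that $m=\varphi_M\,dx$ is $1$-regular. We show that $\varphi_M(x)\asymp x^{b_0-1}(1-x)^{c-1}$ with $c=k(0+)$. Write the density of $-\log\beta_{M,M}$ as $e^{-b_0y}f(y)$, so that $f$ has Laplace transform $\eta(q-b_0)$. The logarithmic derivative of this transform is $-\int_0^\infty e^{-qt}k(t)\,dt$. Hence $yf(y)=(k*f)(y)$. Since $k$ lies between two positive constants, $f(y)\asymp y^{-1}\int_0^yf$.

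The logarithmic derivative is $-1/q+O(1)$ as $q\to0$ and $-c/q+O(q^{-2})$ as $q\to\infty$. By Karamata's Tauberian theorem, $\int_0^yf\asymp y$ at infinity and $\int_0^yf\asymp y^c$ at zero. So $f(y)\asymp\min(y,1)^{c-1}$, as claimed.
\end{proof}

\begin{remark}
For $M=1$ and $a_1=1$, this distribution is, up to a constant factor, the product in \cite{O13} of a lognormal, a Fr\'echet and three $\beta_{2,2}^{-1}$ variables, by \cite{RZ}. We do not claim a finite factorization for $M\ge2$.
\end{remark}

\section{Proofs}

Constants $C,c>0$ may change from line to line. They may depend on $K$, $m$, $\mu_1$ and the exponents fixed below. They never depend on $\lambda$, on $\mu_0\le\mu_1$, on the tree $T$, or on the dimension $N$.

For a function $G$ on $\R^N$ and $\Re(\mu)>0$ put
\[
\langle G\rangle_\mu=(2\pi\mu)^{-N/2}\int_{\R^N}G(x)\,e^{-x\cdot x/2\mu}\,dx .
\]

\begin{lemma}[Main Lemma]\label{main}
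Let $\cK\subset\R^N$ be a closed convex neighborhood of $0$, let $\Pi(u)$ be the point of $\cK$ nearest to $u$, and let $w=u-\Pi(u)$. Let $\mu=|\mu|e^{2i\vartheta}$ with $|\vartheta|<\pi/4$, and let $\sigma=\cos2\vartheta$. Given $r\ge0$, put $\chi=1$ if $|w|\le r$ and $\chi=r^2/|w|^2$ otherwise, and define
\[
x_\tau(u)=|\mu|^{1/2}\bigl(e^{i\tau\vartheta}\,\Pi(u)+e^{i\tau\vartheta\chi}\,w\bigr),\qquad 0\le\tau\le1 .
\]
Suppose that $G$ is holomorphic on an open set containing all $x_\tau(u)$, and that $|G(x_\tau(u))|\le e^{b|w|}$. Then, for $u$ standard Gaussian,
\[
\Bigl|\langle G\rangle_\mu-\E\bigl[G(\sqrt\mu\,u);\ |w|\le r\bigr]\Bigr|
\le2\,e^{-r^2/4+2b^2/\sigma}\;\Pb\bigl(u\in\tfrac12\cK\bigr)^{-4/\sigma}.
\]
\end{lemma}

\begin{proof}
Since $0\in\cK$, we have $\langle\Pi,w\rangle\ge0$. Therefore
\begin{equation}\label{quad}
\Re\frac{x_\tau\cdot x_\tau}\mu=\cos\bigl(2\vartheta(1-\tau)\bigr)|\Pi|^2+2\cos\bigl(\vartheta(2-\tau-\tau\chi)\bigr)\langle\Pi,w\rangle+\cos\bigl(2\vartheta(1-\tau\chi)\bigr)|w|^2
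\end{equation}
is at least $\sigma|u|^2$. The homotopy $x_\tau$ is locally Lipschitz, with derivatives of at most linear growth, and a holomorphic $N$-form is closed. By Stokes' theorem we may integrate over the contour $x_1$ instead of $x_0$. On $\{|w|\le r\}$ we have $x_1=\sqrt\mu\,u$, which gives the expectation in the statement.

Consider $\{|w|>r\}$. Almost everywhere, $P=\nabla\Pi$ is symmetric with $0\le P\le1$ and $Pw=0$. The matrix $|\mu|^{-1/2}\nabla x_1$ acts on $w^\perp$ as $e^{i\vartheta}P+e^{i\vartheta\chi}(1-P)$, and it multiplies $w$ by $e^{i\vartheta\chi}(1-2i\vartheta\chi)$. So its determinant has modulus at most $2$.

At $\tau=1$ the second cosine in \eqref{quad} is at least $5/8$. By concavity the third is at least $\chi+(1-\chi)\sigma\ge(\chi+\sigma)/2$. Also $b|w|\le\sigma|w|^2/8+2b^2/\sigma$. With $s=1-\sigma/4\ge3/4$ we get
\[
b|w|-\Re\frac{x_1\cdot x_1}{2\mu}\le-\frac{|u|^2}2+\frac s2\bigl(|w|^2+\langle\Pi,w\rangle\bigr)-\frac{r^2}4+\frac{2b^2}\sigma .
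\]
For $y\in\frac12\cK$ we have $\langle u-y,w\rangle\ge|w|^2+\frac12\langle\Pi,w\rangle$. Hence $|w|^2+\langle\Pi,w\rangle\le d(u)^2$, where $d(u)=\dist(u,\frac12\cK)$. It remains to show that
\[
\E\,e^{s\,d(u)^2/2}\le\Pb(u\in\tfrac12\cK)^{-s/(1-s)}.
\]
As in \cite{Maurey}, this follows from the Pr\'ekopa--Leindler inequality, because the Gaussian density $\gamma$ satisfies $\gamma((1-s)x+sy)=\gamma(x)^{1-s}\gamma(y)^se^{s(1-s)|x-y|^2/2}$.
\end{proof}

We will use the lemma together with the identity $|\mu|/\sigma=1/\Re(1/\mu)$. This identity is the source of the discs $\cD_R$.

Next we split the field by means of the cones of \cite{BM}. The following lemma and its compactness proof adapt the decomposition theorems of \cite{JSW} and \cite{AJJ}. Let $\mathcal C(z)=\{(y,r):|y-z|<r\le1\}$.

\begin{lemma}[Decomposition]\label{decomp}
There are $s\in(1,3/2)$ and a measure $\nu=a(r)\,dy\,dr/(\pi r^3)$, $0\le a\le1$, such that
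\[
K(x,y)=K_0(x,y)+\nu(\mathcal C(x)\cap\mathcal C(y))\quad\text{on }D\times D.
\]
Here $K_0$ is a continuous covariance whose Cameron--Martin space $\cH_0$ embeds boundedly in $H^s(\R^2)|_D$.
\end{lemma}

\begin{proof}
The cone term equals $K^a(x-y)$, where $K^a(x)=\int_0^1a(r)\phi(x/r)\,dr/r$ and $\phi=\pi^{-1}1_{B(0,1)}*1_{B(0,1)}$. We have $0\le\hat\phi(\xi)\le C(1+|\xi|)^{-3}$. For $a=1$ this gives $\hat K^1\asymp(1+|\xi|)^{-2}$ and $\hat K^1=2\pi|\xi|^{-2}+O(|\xi|^{-3})$. So on distributions supported in $D$,
\[
\langle f,Kf\rangle=\langle f,K^1f\rangle+\mathfrak h(f),
\]
where the quadratic form $\mathfrak h$ is continuous on $H^{-s'}$ for some $s'\in(1,3/2]$.

Fix $s\in(1,s')$ and let $a(r)=(1-r^{2s-2})1_{r\le\rho}$. The function $g_\rho=\hat K^1-\hat K^a$ is comparable to $(1+|\xi|)^{-2s}$ for each $\rho\le1$, and it increases to $\hat K^1$ as $\rho\downarrow0$. The quadratic form of $K_0=K-K^a$ is
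\[
Q_\rho(f)=(2\pi)^{-2}\int g_\rho|\hat f|^2+\mathfrak h(f).
\]
Suppose that along a sequence $\rho\to0$ there are $f_\rho\in H^{-s}$ supported in $D$ with $Q_\rho(f_\rho)<0$ and $\|f_\rho\|_{H^{-s'}}=1$. They are bounded in $H^{-s}$, so a subsequence converges in $H^{-s'}$ to some $f\neq0$. By Fatou's lemma, $f\in H^{-1}$ and $\langle f,Kf\rangle\le0$, a contradiction.

So for small $\rho$ we have $0\le Q_\rho(f)\le C\|f\|^2_{H^{-s}}$ for $f$ supported in $D$. Apply this to combinations of point masses and use duality.
\end{proof}

\paragraph{Blocks and trees.}
Let $W$ be white noise with intensity $\nu$. A \emph{block} $i$ of generation $n_i=n\ge1$ is a cell $\Omega_i=Q\times(2^{-n},2^{1-n}]$, where $Q$ is a dyadic square of side $2^{-n}$ for which
\[
B_i=\{z\in D:\dist(z,Q)\le2^{1-n}\}\ne\emptyset .
\]
Its field $X_i(z)=W(\mathcal C(z)\cap\Omega_i)$ vanishes on $D\setminus B_i$. There is one block $0$ of generation $0$, with $B_0=D$ and an independent field $X_0$ of covariance $K_0$. Let $K_i$ be the covariance of $X_i$. For a set $T$ of blocks put $X_T=\sum_{i\in T}X_i$ and $K_T(z)=\sum_{i\in T}K_i(z,z)$. Let $X^{(n)}$ be the sum over generation $n$, and let $X_{<n}=\sum_{n'<n}X^{(n')}$.

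For $u=(u_n)_{n\ge0}$ in $\cH=\cH_0\oplus L^2(\nu)$, we write $X(u)$, $X^{(n)}(u)$, and so on for the corresponding Cameron--Martin functions. Let $\cH_T$ be the part of $\cH$ that belongs to the blocks of $T$. For $i\neq0$,
\begin{equation}\label{wick}
K_i(z,z)=X(1_{\Omega_i})(z),\qquad \nu(\Omega_i)\le C .
\end{equation}
Extend the functions of $\cH_0$ linearly to $\R^2$ by Lemma \ref{decomp}. The Cauchy--Schwarz inequality in $r$, the decay of $\hat\phi$, and the bound $\hat K^1\le C|\xi|^{-2}$ give
\begin{equation}\label{sob}
\|X^{(n)}(u)(2^{-n}\,\cdot)\|_{H^s}\le C|u_n|,\qquad\|\nabla X(u)\|_{L^2(\R^2)}\le C|u| .
\end{equation}
In particular,
\begin{equation}\label{holder}
\E\bigl(X^{(n)}(z)-X^{(n)}(z')\bigr)^2\le C(2^n|z-z'|)^{2s-2}.
\end{equation}
For $n\ge1$ the variance of $X^{(n)}(z)$ is constant on $D$ and at most $\log2$.

Choose $z_i\in B_i$ and let $\hat B_i=B(z_i,8\cdot2^{-n_i})$. Note that $B_i\subset B(z_i,6\cdot2^{-n_i})$. Let $\prec$ be the transitive closure of the relation ``$n_i<n_j$ and $\hat B_i\cap\hat B_j\ne\emptyset$''. Then $i\prec j$ implies $|z_i-z_j|\le24\cdot2^{-n_i}$. A \emph{tree} is a finite nonempty set $T$ of blocks that contains all predecessors of its elements. Its \emph{leaves} are its maximal elements, and they determine $T$. Joining each block to its dyadic parent, and those of generation $1$ to block $0$, makes $T$ a rooted tree of bounded degree. So there are at most $C^n$ trees with $n$ blocks.

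The next proof is Talagrand's chaining argument for small ball probabilities \cite{Tal}.

\begin{lemma}[Small Balls]\label{ball}
For every tree $T$ and $y\ge1$, $\ \Pb(\|X_T\|_\infty\le y)\ge\exp(-C|T|/y^2)$.
\end{lemma}

\begin{proof}
For $z\in D$ let $i(z)\in T$ be a block of largest generation with $z\in B_{i(z)}$. Let $\ell\ge1$. If $i(z)$ and $i(z')$ have a common dyadic ancestor within $\ell$ generations of both, then $\E(X_T(z)-X_T(z'))^2\le C\ell$ by \eqref{holder}. If $n_{i(z)}\le\ell$, then $\E X_T(z)^2\le C\ell$. Some residue class of generations modulo $\ell$ contains at most $|T|/\ell$ blocks of $T$.

Hence, for $\varepsilon\ge1$, the set $\{X_T(z)\}\cup\{0\}\subset L^2(\Pb)$ has an $\varepsilon$-net made of $0$ and at most $C|T|\varepsilon^{-2}$ other points. For $\varepsilon\le1$, subdividing each $B_i$ gives the bound $C|T|\varepsilon^{-\beta}$ with $\beta=2/(s-1)$.

Take such nets for $\varepsilon=2^jy$, $j\in\mathbb Z$. The $j$th net has at most $C|T|y^{-2}\max(4^{-j},2^{-\beta j})$ nonzero points. Link each of them to a nearest point of the next net, and require the increment along this link to be at most $2^{-|j|/2}y/6$ in absolute value. Together these conditions imply $\|X_T\|_\infty\le y$. The negative logarithm of the probability of one condition is at most $C(1+j)$ for $j\ge0$, and at most $C\exp(-c2^{|j|})$ for $j<0$. By \v Sid\'ak's inequality \cite{Sidak}, the Gaussian measure of an intersection of symmetric slabs is at least the product of their measures. Summing over $j$ gives the claim.
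\end{proof}

A \emph{node} is a pair $v=(z,n)$ with $z\in D$ and level $n\ge0$. A set of nodes is \emph{separated} if distinct nodes of the same level $n$ are more than $4\cdot2^{-n}$ apart. Fix an integer $\ell$ with $2^\ell\ge400\Lambda$. Let $B_v=B(z,8\cdot2^{-n})$ and
\[
o_v(u)=\max_{n\le n'\le n+\ell}\ \sup_{y\in D\cap B_v}\bigl|X_{<n'}(u)(y)-X_{<n}(u)(z)\bigr| .
\]
We write $o_v$ for the same quantity formed from the random field.

\begin{lemma}[Oscillations]\label{osc}
Let $S$ be a finite separated set of nodes. Then $\E o_v\le C$ and $\sum_{v\in S}o_v(u)\le C|S|^{1/2}|u|$. Consequently $\E\exp(b\sum_{v\in S}o_v)\le e^{C(b+b^2)|S|}$ for $b\ge0$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{holder} and Dudley's inequality. The third follows from the first two by Gaussian concentration.

For the second, we may assume that $u$ has finitely many generations. Put $f_{n'}=X^{(n')}(u)$ and $f=\sum f_{n'}$. For $v$ of level $n$, define $e_{v,n'}$ as follows. If $n'<n$, it is the distance in $L^\infty(B_v)$ from $f_{n'}$ to the affine functions. If $n\le n'<n+\ell$, it is $\sup_{B_v}|f_{n'}|$. If $n'\ge n+\ell$, it is the mean of $|f_{n'}|$ over $B_v$. The oscillation of an affine function on a disc is comparable to its mean oscillation. So Poincar\'e's inequality gives
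\[
o_v(u)\le C\,2^{n}\int_{B_v}|\nabla f|+C\sum_{n'}e_{v,n'} .
\]
The discs of one level have bounded overlap. By \eqref{sob} and the local Sobolev embedding, the sum of $e_{v,n'}^2$ over the nodes of level $n$ is at most $C2^{-(2s-2)|n-n'|}|u_{n'}|^2$. By Young's inequality the second term therefore has norm at most $C|u|$ in $\ell^2(S)$.

The first terms add up to at most $C\|\nabla f\|_2\,\|\sum_v2^{n}1_{B_v}\|_2$. Each $B_v$ meets at most $C$ discs of each level $n'\le n$. So the square of the last norm is at most $C\sum_v\sum_{n'\le n}2^{n'-n}\le C|S|$.
\end{proof}

Fix $p'\in(1,p_0]$ with $\mu_1p'<2\alpha$. Then fix $p\in(1,p')$ so close to $p'$ that
\begin{equation}\label{kappa}
\kappa\triangleq\mu_1p(p'-1)/2<\alpha(p-1).
\end{equation}
For $z\in D$ and $n\ge1$, consider the chaos with parameter $\mu_0$ built from the generations $\ge n$ only. Let $Y(z,n)$ be its mass on $B=B(z,12\cdot2^{-n})$, divided by $m(B)$. It depends only on the noise in $B(z,14\cdot2^{-n})\times(0,2^{1-n}]$.

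\begin{lemma}[Fine Scales]\label{fine}
Uniformly in $z$, $n$ and $\mu_0\le\mu_1$, we have $\E Y^{p'}\le C$, and $\Pb(Y\le y)\to0$ as $y\to0$.
\end{lemma}

\begin{proof}
The martingale increment at generation $n'\ge n$ is a sum over dyadic squares $Q$ of side $2^{-n'}$. Given the earlier generations, the terms are centered and fall into $C$ families of independent variables. For such a family, $\E|\sum\xi_Q|^{p'}\le2\sum\E|\xi_Q|^{p'}$ by \cite{vBE}. By Jensen's inequality and \eqref{reg}, the $p'$th moment of the increment is at most
\[
C\sum_Qm(Q\cap B)^{p'}2^{(n'-n)\mu_1p'(p'-1)/2}\le C\,m(B)^{p'}2^{-(n'-n)(p'-1)(\alpha-\mu_1p'/2)} .
\]
This proves the first claim. It also gives $\E Y=1$, and hence $\Pb(Y\ge1/2)\ge c$.

Given $J$, by \eqref{perfect} there is $j=j(J)\ge1$ such that $D\cap B(z,2^{-n})$ contains points $y_1,\dots,y_J$ that are more than $28\cdot2^{-n-j}$ apart. The variables $Y(y_i,n+j)$ are independent, and $Y(z,n)\ge c_Je^{-\xi}\max_iY(y_i,n+j)$. Here $\xi$ is $\sqrt{\mu_1}$ times the supremum on $D\cap B$ of $|X_{<n+j}-X_{<n}|$, so $\E\xi\le C_J$. The second claim follows by taking $J$ large.
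\end{proof}

\paragraph{The skeleton of a tree.}
Let $L$ be the set of leaves of $T$. Choose a maximal subset $L'\subset L$ with disjoint discs $\hat B_j$, and let $k=|L'|$. Leaves of different generations have disjoint discs. So the disc of every leaf meets that of an element of $L'$ of the same generation. Hence $|L|\le Ck$, and at most $C^k$ trees give the same $L'$. Moreover,
\begin{equation}\label{near}
\text{for each $i\in T$ there is $j\in L'$ with $n_j\ge n_i$ and }B_i\subset B(z_j,46\cdot2^{-n_i}).
\end{equation}

Choose nested sets $N_0\subset N_1\subset\cdots$, where $N_n$ is a maximal subset of $\{z_j\}_{j\in L'}$ with mutual distances greater than $4\cdot2^{-n}$. We make this choice depend only on $L'$. Let $l_j$ be the first $n$ with $z_j\in N_n$. Since $z_j$ is more than $8\cdot2^{-n_j}$ away from the other points, $l_j\le n_j$. The nodes $(z_j,n)$, $l_j\le n\le n_j$, form the \emph{path} of $j$. Exactly one path starts at level $0$. Let $V$ be the union of the paths; it is a separated set of nodes.

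For $n\le n_j$, the point $z_j$ is within $4\cdot2^{-n}$ of some $z_{j'}\in N_n$. Necessarily $n\le n_{j'}$, so $(z_{j'},n)\in V$. Together with \eqref{near} this gives $|T|\le C|V|$. Define
\[
\omega_T=\prod_{j\in L'}\Bigl(\frac{m(z_j,2^{-n_j})}{m(z_j,2^{-l_j})}\Bigr)^p\,2^{\kappa(n_j-l_j)} .
\]

\begin{lemma}[Summation]\label{sum}
There are $\delta,\eta>0$ such that $\sum_T\eta^{k}e^{4\delta|V|}\omega_T<\infty$.
\end{lemma}

\begin{proof}
It suffices to sum over the sets $L'$. Attach each path with $l_j\ge1$ to a node $(z,l_j-1)\in V$ with $|z-z_j|\le8\cdot2^{-l_j}$. This arranges the paths in a rooted tree. Fix the node of attachment and the generation $n_j$. By \eqref{reg}, the sum of $(m(z_j,2^{-n_j})/m(z_j,2^{-l_j}))^p$ over the possible blocks $j$ is at most $C2^{-\alpha(p-1)(n_j-l_j)}$. The same bound holds for the path that starts at level $0$.

By \eqref{kappa}, choose $\delta,x>0$ with $\rho e^x<1$, where $\rho=e^{4\delta}2^{\kappa-\alpha(p-1)}$. We claim that the total weight of the trees of paths that can start from a given node, or at level $0$, is at most $x$. Use induction on their height. The sets of subtrees attached to one node have total weight at most $e^x$. So the weight in question is at most $C\eta\sum_{n\ge1}(\rho e^x)^n$, which is at most $x$ for small $\eta$.
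\end{proof}

The following estimate involves only real fields. Along a path, the local mass either is small and decays geometrically, or is large. In the second case a disc beside the path also has large mass, and the factor $e^{-Z(D)/16}$ penalizes it.

\begin{lemma}[Leaves]\label{leaves}
Let $u\in\cH_T$ be real and $Z(dz)=\lambda e^{X(u)(z)}M_{\mu_0}(dz)$. Then
\[
\E\Bigl[e^{-Z(D)/16}\prod_{j\in L'}\min\bigl(1,Z(B_j)\bigr)^p\Bigr]\le C^ke^{\delta|V|}\,\omega_T\,\min(\lambda,1)\,\exp\Bigl(11\sum_{v\in V}o_v(u)\Bigr).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: paths.} Put $O_v=o_v(u)+\sqrt{\mu_0}\,o_v$ and
\[
U(z,n)=\log\bigl(\lambda m(z,2^{-n})\bigr)+X_{<n}(u)(z)+\sqrt{\mu_0}X_{<n}(z)-\tfrac12\mu_0\E X_{<n}(z)^2 .
\]
For $v=(z,n)$ let $d_v=U(z,n+1)-U(z,n)$. Then $|d_v|\le C+O_v$.

Let $v_j=(z_j,n_j)$ and $Y_j=Y(z_j,n_j+1)$. Since $j$ is a leaf, the blocks of $T$ of generation greater than $n_j$ vanish on $B_j$. Hence
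\[
Z(B_j)\le Ce^{U(z_j,n_j+1)+2O_{v_j}}\,Y_j .
\]
Let $U_*\ge0$ be a constant chosen in Step 3. Call $v$ \emph{heavy} if $U(v)\ge U_*$, and \emph{light} otherwise. By concavity, each step of a path increases $\min(U,U_*)$ by at most $d_v1_{\{v\text{ light}\}}$. At the start of a path, $\min(U,U_*)\le U_*$. At level $0$, $U=\log\lambda$. So the random variable in the lemma is at most $C^ke^{pU_*k}\min(\lambda,1)F_1^pF_2$, where
\[
F_1=e^{\sum_Vd_v}\prod_j(1+Y_j),\qquad
F_2=e^{-Z(D)/16}\prod_je^{4O_{v_j}}\prod_{v\text{ heavy}}Ce^{2O_v}.
\]
The variables $d_v$ and $Y_j$ depend on disjoint parts of the noise, because $V$ is separated and the discs $\hat B_j$ are disjoint. So Lemma \ref{fine} and \eqref{kappa} give
\[
\|F_1^p\|_{p'/p}\le C^k\omega_T\,e^{2\sum_V o_v(u)}.
\]
By H\"older's inequality it remains to prove
\begin{equation}\label{F2}
\|F_2\|_b\le C^ke^{\delta|V|}e^{9\sum_V o_v(u)},\qquad b=p'/(p'-p).
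\end{equation}

\emph{Step 2: side discs.} Call $v=(z,n)\in V$ \emph{bad} if $2^{-n}/(2\Lambda)\le|z_j-z|\le2\cdot2^{-n}$ for some $j\in L'$, and \emph{good} otherwise. If $v$ is bad, the point of $N_{n+\ell}$ nearest to this $z_j$ differs from $z$ and is within $3\cdot2^{-n}$ of it. That point is not in $N_n$, so it is some $z_{j'}$ with $n<l_{j'}\le n+\ell$. Each $j'$ arises from at most $C$ nodes. So there are at most $Ck$ bad nodes.

For good $v$, use \eqref{perfect} to choose $y_v\in D$ with $2^{-n}/\Lambda\le|y_v-z|\le2^{-n}$. Every point of the disc $\tilde B_v=B(y_v,14\cdot2^{-n-\ell})$ is at distance between $2^{-n}/(4\Lambda)$ and $2\cdot2^{-n}$ from $\{z_j\}_{j\in L'}$. So each $\tilde B_v$ meets at most $C$ others. By \eqref{near}, the blocks of $T$ of generation at least $n+\ell$ vanish on $D\cap\tilde B_v$. With $Y_v=Y(y_v,n+\ell)$, the doubling property now gives $Z(\tilde B_v)\ge ce^{U(v)-O_v}Y_v$. Hence, for some $c_2>0$,
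\begin{equation}\label{side}
e^{-Z(D)/16}\le\prod_{v\text{ good}}\exp\bigl(-c_2e^{U(v)-O_v}Y_v\bigr).
\end{equation}

\emph{Step 3: heavy nodes.} Given $\varepsilon\in(0,1/2)$, choose $y>0$ with $\Pb(Y\le y)\le\varepsilon$ by Lemma \ref{fine}. Then choose $U_*$ with $\exp(-c_2e^{U_*}\varepsilon y)\le\varepsilon$. Let $\xi_v=\max(\varepsilon,1_{\{Y_v\le y\}})$. For a heavy good node, the factor in \eqref{side} is at most $e^{O_v}\xi_v$. This is trivial if $e^{O_v}\ge1/\varepsilon$ or $Y_v\le y$, and otherwise it follows from the choice of $U_*$. Let $S_0$ consist of the bad nodes and the nodes $v_j$. Then
\[
F_2\le C^ke^{9\sum_Vo_v(u)}\,e^{C\sum_{S_0}o_v}\prod_{v\text{ good}}\bigl(1+Ce^{Co_v}\xi_v\bigr).
\]
By Lemma \ref{osc}, the factor indexed by $S_0$ has $L^{2b}$ norm at most $C^k$. Since $\xi_v\le1$, the $2b$th power of the last product is bounded by a product of the same form, which we expand over sets $S$ of good nodes.

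Each $S$ contains $c|S|$ nodes with disjoint discs $\tilde B_v$, and their variables $\xi_v$ are independent with mean at most $2\varepsilon$. By the Cauchy--Schwarz inequality and Lemma \ref{osc}, the term of $S$ has mean at most $(C\varepsilon^c)^{|S|}$, with $C,c$ independent of $\varepsilon$. The sum over $S$ is at most $(1+C\varepsilon^c)^{|V|}$. Taking $\varepsilon$ small proves \eqref{F2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{disc}]
\emph{Step 1: the expansion.} Let $M_{\mu_0}$ now be built from an independent copy of the field. For small real $\mu>0$, and for $T$ a tree or the empty set, put
\[
\Phi(T)=\E\exp\Bigl(-\lambda\int e^{\sqrt\mu X_T-\mu K_T/2}\,dM_{\mu_0}\Bigr),\qquad
\Delta_T=\sum_{I\subset L}(-1)^{|I|}\,\Phi(T\setminus I).
\]
Let $T_n$ consist of all blocks of generation at most $n$. Then
\[
\Phi(T_n)=\Phi(\emptyset)+\sum_{\text{trees }T\subset T_n}\Delta_T.
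\]
Indeed, the coefficient of $\Phi(T')$ on the right is the sum of $(-1)^{|I|}$ over all sets $I$ of minimal elements of $T_n\setminus T'$. It vanishes unless $T'=T_n$.

The integral in $\Phi(T_n)$ is a conditional expectation of the mass of a chaos with parameter $\mu_0+\mu$, and it converges to that mass. So $\Phi(T_n)\to\cL(\lambda,\mu_0+\mu)$, while $\Phi(\emptyset)=\cL(\lambda,\mu_0)$. It therefore suffices to continue each $\Delta_T$ to $\cD_R$ in such a way that, for some $\delta'>0$,
\begin{equation}\label{goal}
\sum_Te^{\delta'|T|}\sup_{\mu\in\cD_R}|\Delta_T/\mu|\le C\min(\lambda,1).
\end{equation}

\emph{Step 2: interpolation at the leaves.} Multiply the covariance of each leaf $i$ by $t_i\in[0,1]$, and put $t_i=1$ for the other blocks of $T$. Differentiating once in each $t_i$, $i\in L$, and integrating by parts, we obtain
\[
\Delta_T=(\mu/2)^{|L|}\int_{[0,1]^L}\E\,\Upsilon(Z_t)\,dt,\qquad
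Z_t(dz)=\lambda\, e^{\sum_{i\in T}(\sqrt{\mu t_i}X_i(z)-\mu t_iK_i(z,z)/2)}M_{\mu_0}(dz),
\]
where
\[
\Upsilon(Z)=e^{-Z(D)}\sum_\pi(-1)^{|\pi|}\int\prod_{i\in L}K_i\bigl(y_{\pi(i,1)},y_{\pi(i,2)}\bigr)\,Z^{\otimes|\pi|}(dy).
\]
Here $\pi$ runs over the partitions of $L\times\{1,2\}$ that separate $(i,1)$ from $(i,2)$ for every $i$, and there is one variable $y$ for each class. The other partitions cancel against the derivatives of the terms $\mu t_iK_i(z,z)/2$.

A partition contributes only if the sets $B_i$ in each class have a common point. Each $B_i$, $i\in L$, meets at most $C$ others, so at most $C^k$ partitions contribute. In each of them, the $2k$ elements of $L'\times\{1,2\}$ lie in distinct classes. Let $Z=e^{i\psi}|Z|$ be a complex measure with $|\psi|\le1$. Since $\cos1>1/2$ and the sets $B_i$ have bounded overlap,
\begin{equation}\label{Ups}
\begin{aligned}
|\Upsilon(Z)|&\le C^ke^{-|Z|(D)/2}\prod_{i\in L}\bigl(1+|Z|(B_i)\bigr)^4\prod_{j\in L'}\min\bigl(1,|Z|(B_j)\bigr)^2\\
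&\le C^ke^{-|Z|(D)/4}\prod_{j\in L'}\min\bigl(1,|Z|(B_j)\bigr)^p .
\end{aligned}
\end{equation}

\emph{Step 3: complex variance.} Let $\mathbf e=\sum_{i\in T\setminus\{0\}}\sqrt{t_i}\,1_{\Omega_i}$, so that $|\mathbf e|^2\le C|V|$. Take increasing subspaces $\R^N\subset\cH_T$ that contain $\mathbf e$ and have dense union. Let $\Theta:\R^N\to\cH_T$ multiply the component in block $i$ by $\sqrt{t_i}$. Define
\[
G(x)=e^{-x\cdot\mathbf e/2-\mu|\mathbf e|^2/8}\;\E\,\Upsilon\bigl(\lambda\, e^{X(\Theta x)(z)-\mu t_0K_0(z,z)/2}M_{\mu_0}(dz)\bigr).
\]
For real $\mu$, \eqref{wick} and the Cameron--Martin formula show that $\langle G\rangle_\mu\to\E\Upsilon(Z_t)$ as $N\to\infty$. For large $R$, the function $\mu\mapsto\langle G\rangle_\mu$ is holomorphic on $\cD_R$, and $G$ is holomorphic on $\{\|\Im X(\Theta x)\|_\infty<1\}$. Introduce the seminorm
\[
\cN(u)=11\sum_{v\in V}o_v(\Theta u)+|u\cdot\mathbf e| .
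\]
By \eqref{Ups} and Lemma \ref{leaves}, if $\|\Im X(\Theta x)\|_\infty\le1/2$ then
\[
|G(x)|\le C^ke^{(\delta+C|\mu|)|V|}\,\omega_T\min(\lambda,1)\,e^{\cN(\Re x)} .
\]

Since $\Theta$ is a contraction, Anderson's inequality shows that Lemmas \ref{ball} and \ref{osc} also hold for $X(\Theta u)$ with $u$ standard Gaussian. In particular $\E\cN\le C|V|$ and $\cN(u)\le C|V|^{1/2}|u|$. Let
\[
\cK=\bigl\{u:\ |\mu|^{1/2}\|X(\Theta u)\|_\infty\le\tfrac12,\ \ |\mu|^{1/2}\cN(u)\le\delta|V|\bigr\}.
\]
For small $|\mu|$, Lemma \ref{ball} and Gaussian concentration give
\[
\Pb(u\in\tfrac12\cK)\ge e^{-C|\mu||V|}-e^{-c|V|/|\mu|}\ge e^{-C'|\mu||V|}.
\]
Apply Lemma \ref{main} to a constant multiple of $G$, with $r=0$ and $b=C(|\mu||V|)^{1/2}$. This is allowed, because $\Im x_\tau\in|\mu|^{1/2}\cK$ and $\cN(\Re x_\tau)\le\delta|V|+b|w|$. Since $|\mu|/\sigma<1/R$, we find
\[
|\langle G\rangle_\mu|\le C^ke^{(2\delta+C/R)|V|}\,\omega_T\min(\lambda,1),
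\]
uniformly in $N$ and $t$. By Vitali's theorem $\Delta_T$ extends to $\cD_R$, and for large $R$
\[
|\Delta_T|\le(C|\mu|)^ke^{3\delta|V|}\omega_T\min(\lambda,1).
\]
Now \eqref{goal} follows from Lemma \ref{sum} and $|T|\le C|V|$. Finally, every point of $(0,\mu_1]$ lies in $\mu_0+\cD_R$ for some $\mu_0\le\mu_1$, which gives real-analyticity.
\end{proof}

\begin{remark}\label{decay}
If $\mu_0=0$ and $A>0$, then \eqref{goal} holds with $\min(\lambda,\lambda^{-A})$ on the right, where $C$ and $R$ depend on $A$. Indeed, \eqref{Ups} leaves a factor $e^{-Z(D)/16}$ that Lemma \ref{leaves} does not use. It is at most $C_A\lambda^{-A}e^{A\|X(u)\|_\infty}$. We add $A\|X(\Theta u)\|_\infty$ to $\cN$, which preserves the two bounds on $\cN$.
\end{remark}

In the next two proofs we use a classical consequence of the Phragm\'en--Lindel\"of principle. If a function of exponential growth has a Laplace transform that is $O(e^{-\theta t_0})$ as $\theta\to+\infty$, then it vanishes almost everywhere on $[0,t_0]$.

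\begin{proof}[Proof of Theorem \ref{law}]
After normalization, $\varphi\,m$ is $\alpha$-regular. So we may assume that $\varphi=\lambda$ is constant. Write $\cB=\cB[\lambda]$ and $\hat S_l(t)=\int I_0(2\sqrt{tH_l})\,dm^{\otimes l}$. From $|I_0(2\sqrt x)|\le e^{2\sqrt{|x|}}$ and \eqref{mombound},
\begin{equation}\label{Shat}
|\hat S_l(t)|\le C^le^{|t|/\mu}\qquad\text{if }\mu l\le c_1 .
\end{equation}
The choice $\mu=c_1/l$ shows that \eqref{Bdef} converges locally uniformly in $t\in\mathbb C$.

By Theorem \ref{disc} with $\mu_0=0$, the function $f(\theta)=\theta^{-1}(\cL(\lambda,1/\theta)-e^{-\lambda})$ is holomorphic and $O(|\theta|^{-2})$ on $\Re(\theta)\ge R$, after increasing $R$. So it is the Laplace transform of the continuous function
\begin{equation}\label{brom}
b(t)=\frac1{2\pi i}\int_{\Re\zeta=R}e^{\zeta t}f(\zeta)\,d\zeta,\qquad |b(t)|\le Ce^{Rt}.
\end{equation}
To identify $b$, fix $t_0$, let $\theta\to+\infty$, and put $N=\lfloor c_1\theta/2\rfloor$. Taylor's formula and \eqref{mombound} give
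\begin{equation}\label{bonf}
\cL(\lambda,1/\theta)=\sum_{l<N}\frac{(-\lambda)^l}{l!}S_l(1/\theta)+O\Bigl(\frac{(C\lambda)^N}{N!}\Bigr),
\end{equation}
and the error decays faster than any exponential of $\theta$. For $l<N$ we have $S_l(1/\theta)=\theta\int_0^\infty e^{-\theta t}\hat S_l(t)\,dt$. By \eqref{Shat} with $\mu=2/\theta$, the part $t>t_0$ of this integral is at most $2C^le^{-\theta t_0/2}$. On $[0,t_0]$, the terms $l\ge N$ of \eqref{Bdef} again decay faster than any exponential of $\theta$. Hence
\[
\cL(\lambda,1/\theta)=\theta\int_0^{t_0}e^{-\theta t}\cB(t)\,dt+O(e^{-\theta t_0/2}).
\]
It follows that $e^{-\lambda}+b=\cB$ on $[0,t_0/2]$. As $t_0$ is arbitrary, this proves the growth bound and \eqref{small}.

For \eqref{all} we use Lindel\"of's summation method \cite{Hardy}. Fix $\theta=1/\mu>1/(2\alpha)$. Let $E_\epsilon(\zeta)=\int_0^\infty e^{\zeta t}t^{-\epsilon t}dt$, an entire function. By \eqref{brom},
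\[
\int_0^\infty e^{-\theta t}t^{-\epsilon t}b(t)\,dt=\frac1{2\pi i}\int_{\Re\zeta=R}f(\zeta)E_\epsilon(\zeta-\theta)\,d\zeta .
\]
If $\theta\le R$, then $f$ is holomorphic near $[\theta,R]$ by Theorem \ref{disc}, and we indent the contour so that it passes to the left of this segment. On the resulting contour, $|\zeta-\theta|$ and $|\arg(\zeta-\theta)|$ are bounded below. Rotating the $t$-axis in $E_\epsilon$ by a fixed angle less than $\pi/2$ shows that $E_\epsilon(\zeta-\theta)$ is bounded there, uniformly in $\epsilon\le1$, and tends to $1/(\theta-\zeta)$. Closing the contour to the right gives the limit $f(\theta)$. Adding the contribution of the constant $e^{-\lambda}$ gives \eqref{all}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{unique}]
The estimate \eqref{bonf} uses only the moments, so it also holds for $Z_{1/\theta}$. The difference of the two Laplace transforms, divided by $\theta^2$, is the Laplace transform of a function of exponential growth, as in \eqref{brom}. It decays faster than any exponential as $\theta\to+\infty$, so it vanishes. Real-analyticity extends the equality to all $\mu<2\alpha$.
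\end{proof}

\begin{proof}[Proof of Theorem \ref{replica}]
\emph{Step 1: reduction to one tree.} We start from
\[
\E[M_\mu(D)^q]-1=\frac1{\Gamma(-q)}\int_0^\infty\lambda^{-q-1}\bigl(\cL(\lambda,\mu)-e^{-\lambda}\bigr)\,d\lambda .
\]
For $0<\Re(q)<1$, real-analyticity follows from this formula and Theorem \ref{disc}.

Now let $\mu_0=0$, and let $q$ range over a compact subset of $\{\Re(q)<1\}$. Use Remark \ref{decay} with $A>2|q|$. It shows that $\E[M_\mu(D)^{-2|q|}]$ is bounded for small $\mu$, and that the formula is valid for these $q$. It also gives
\[
\E[M_\mu(D)^q]=1+\sum_{n\ge1}F_n(\mu),\qquad|F_n(\mu)|\le C|\mu|e^{-\delta'n}\ \text{ on }\cD_R,
\]
where $F_n$ collects the trees with $n$ blocks. As in \eqref{brom}, $F_n(\mu)=\int_0^\infty e^{-t}b_n(\mu t)\,dt$ with
\begin{equation}\label{bn}
|b_n(t)|\le Ce^{-\delta'n}e^{Rt},\qquad t\ge0 .
\end{equation}
The function $F_n$ is a signed sum of at most $C^n$ functions
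\[
\Psi_T(\mu)=\E\Bigl(\int e^{\sqrt\mu X_T-\mu K_T/2}\,dm\Bigr)^q,\qquad|T|\le n .
\]
We claim that there are $C_1$ and coefficients $a_j=a_j(T)$ such that $\Psi_T$ is holomorphic on $\cD_{C_1n}$ and
\begin{equation}\label{gevrey}
\Bigl|\Psi_T(\mu)-\sum_{j<J}a_j\mu^j\Bigr|\le C^{n+J}J!\,|\mu|^J,\qquad\mu\in\cD_{C_1n},\ J\ge0 .
\end{equation}

\emph{Step 2: proof of the claim.} Let $f=X(u)$ with $u\in\cH_T$ real and $|u|=\rho$. Fix a small $\mu_*>0$. The Cameron--Martin formula and the Cauchy--Schwarz inequality give $\int e^{f}dm\le S_2(\mu_*)^{1/2}e^{\rho^2/2\mu_*}$. Using Jensen's inequality for $\rho\le1$, we get
\[
\log\int e^{|f|}dm\le C(\rho+\rho^2).
\]
For $|\zeta|\le1$ let $m_\zeta$ be the probability measure proportional to $e^{\Re(\zeta) f}m$. Jensen's inequality with $\beta=1+1/\rho$ gives
\[
\int|f|\,dm_\zeta\le\frac1\beta\log\Bigl(\int e^{(1+\beta)|f|}dm\int e^{|f|}dm\Bigr)\le C(\rho+\rho^2).
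\]
So there is $c_0\in(0,1)$ such that, for complex $\psi$,
\begin{equation}\label{nonzero}
\Bigl|\frac{\int e^{\psi+\zeta f}dm}{\int e^{\Re(\zeta)f}dm}-1\Bigr|\le\frac12
\qquad\text{if }\ \|\psi\|_\infty\le2c_0\ \text{ and }\ |\Im\zeta|(\rho+\rho^2)\le2c_0 .
\end{equation}

Choose $C_1\ge\max(R,4/c_0^2)$ so large that $\|K_T\|_\infty\le C_1c_0n$. On a subspace $\R^N\subset\cH_T$ let
\[
G(x,\mu)=\Bigl(\int e^{X(x)-\mu K_T/2}dm\Bigr)^q,
\]
with the principal branch. By Vitali's theorem it suffices to prove \eqref{gevrey} for $\langle G\rangle_\mu$, uniformly in $N$.

Apply Lemma \ref{main} with $r=c_0|\mu|^{-1/2}$ and $\cK=\{u:\|X(u)\|_\infty\le r\}$. Here $\rho=|\mu|^{1/2}|w|$, $\zeta=e^{i\tau\vartheta\chi}$ and $\chi=\min(1,c_0^2/\rho^2)$. So \eqref{nonzero} applies at every point $x_\tau(u)$. Therefore $G$ is holomorphic near these points and bounded there by $Ce^{C(n|\mu|)^{1/2}|w|}$. Since $n|\mu|/\sigma\le1/C_1$, Lemmas \ref{main} and \ref{ball} give
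\begin{equation}\label{far}
\langle G\rangle_\mu=\E\bigl[G(\sqrt\mu u,\mu);\ |w|\le r\bigr]+O(e^{-c/|\mu|}).
\end{equation}

Let $\|\cdot\|_*$ be the norm whose unit ball is $\{\|X(u)\|_\infty\le c_0\}+\{|u|\le c_0\}$, and put $\mathfrak g=\max(\|u\|_*,\sqrt{C_1n})$. The event in \eqref{far} is $\{\mathfrak g^2|\mu|\le1\}$. The function $\mathfrak g$ is $c_0^{-1}$-Lipschitz, and its median is at most $C\sqrt n$ by Lemma \ref{ball}. Hence $\E\mathfrak g^{2J}\le C^J(n+J)^J\le C^{n+J}J!$.

By \eqref{nonzero}, the function $\gamma\mapsto G(\gamma u,\gamma^2)$ is holomorphic and bounded by $C$ on $|\gamma|\le1/\mathfrak g$. So its Taylor coefficients satisfy $|G_i(u)|\le C\mathfrak g^i$. They are odd in $u$ for odd $i$. Both on the event and off it,
\[
\Bigl|G(\sqrt\mu u,\mu)1_{\{\mathfrak g^2|\mu|\le1\}}-\sum_{i<2J}G_i(u)\mu^{i/2}\Bigr|\le C(2J+1)\,\mathfrak g^{2J}|\mu|^J .
\]
Take expectations and use $e^{-c/|\mu|}\le c^{-J}J!|\mu|^J$ in \eqref{far}. This proves \eqref{gevrey} with $a_j=\E G_{2j}$.

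\emph{Step 3: the Borel transform.} The bound \eqref{gevrey} passes to $F_n$, with new coefficients $a_j$. As in the Nevanlinna--Sokal theorem \cite{Sokal},
\[
b_n^{(j)}(t)=a_j+\frac1{2\pi i}\int_{\Re\theta=2C_1n}e^{\theta t}\theta^{j-1}\Bigl(F_n(1/\theta)-\sum_{i\le j}a_i\theta^{-i}\Bigr)d\theta .
\]
So $|b_n^{(j)}(t)|\le C^{n+j}j!\,e^{Cnt}$ for $t\ge0$. Given $t_0$, the functions $b_n$ thus extend to a fixed complex neighborhood of $[0,t_0]$, where they are bounded by $C(t_0)^n$. On the segment itself they decay exponentially in $n$, by \eqref{bn}. By the two-constants theorem, $1+\sum_nb_n$ converges uniformly in a smaller neighborhood. Its sum is therefore analytic along $[0,\infty)$, and it is $O(e^{Rt})$ there. By Watson's lemma, $\E[M_\mu(D)^q]$ is the Borel sum of its asymptotic expansion as $\mu\downarrow0$.

It remains to identify this expansion. For $x>0$ and $J\ge1$,
\[
\Bigl|x^q-\sum_{i<2J}\binom qi(x-1)^i\Bigr|\le C_J(x-1)^{2J}\bigl(1+x^{-|q|}\bigr).
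\]
Put $x=M_\mu(D)$. By the Cauchy--Schwarz inequality, \eqref{Pj} and Step 1, the right side has mean $O(\mu^J)$. By \eqref{Pj} again, the coefficient of $\mu^j$ is $\sum_i\binom qic_{j,i}=P_j(q)$.
\end{proof}

\section{Conclusions}

We have shown that the integer moments of a one- or two-dimensional Gaussian multiplicative chaos, taken as functions of the intermittency, determine its law. The Laplace functional is given by the series \eqref{Bdef} and the integral \eqref{all}, and the Mellin transform is the Borel sum of its intermittency expansion. This proves Ostrovsky's uniqueness conjecture, in the form of Theorem \ref{replica} and Corollary \ref{unique}, for admissible kernels in these dimensions. It also gives the joint law of the masses of several sets, and the Selberg transform of every $\beta_{M,M}$.

Three questions remain open. We do not treat dimensions three and higher, where the bound of Lemma \ref{osc} fails already for smooth functions. We do not treat kernels whose regular part is merely continuous. Finally, we have removed the factor $t^{-\epsilon t}$ only for small $\mu$, and we do not know the exact range in which the Borel integral \eqref{small} converges.

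\end{document}
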